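# The BCOV Feynman rule and the conifold gap for anticanonical threefolds in Fano fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a smooth anticanonical divisor in a smooth Fano fourfold $X$ of any Picard rank. We prove the BCOV Feynman rule for the Gromov–Witten theory of $Z$ in all genera, with holomorphic ambiguities regular off the spectrum of $c_1(X)\star$. Finite generation, the holomorphic anomaly equations and genus-independent convergence follow. We also prove the conifold gap, with its Bernoulli coefficient, at every simple eigenvalue of $c_1(X)\star$. This covers all thirteen hypergeometric Calabi–Yau threefolds and the anticanonical hypersurfaces of all 124 smooth toric Fano fourfolds.

## 1. Introduction

### 1.1. Previous results

Bershadsky, Cecotti, Ooguri and Vafa [BCOV] predicted that a certain Feynman sum of the Gromov–Witten potentials of a Calabi–Yau threefold is a rational function on the mirror moduli space. This implies finite generation [YY]. The conifold gap conjecture [HKQ] prescribes the poles of that function.

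The Feynman rule and finite generation were proved for the quintic by Chang–Guo–Li [CGL] (see also [GJR]), and for $Z_6,Z_8,Z_{10}$ by Lei [Lei]. Chang–Guo–You–Zhang [CGYZ] proved the gap for these four one-parameter hypersurfaces. They describe the Feynman rule for toric complete intersections as work in progress. For the gap in noncompact toric geometries, see [Bri, CCFZ].

To my knowledge, the Feynman rule and the gap were both open for the other nine hypergeometric threefolds, and for multi-parameter hypersurfaces such as the bicubic in $\mathbb P^2\times\mathbb P^2$.

### 1.2. Notation

Let $X$ be a smooth Fano fourfold, $D=c_1(X)$, and $Z\in|-K_X|$ a smooth divisor. Write $|\gamma|$ for complex degree. Fix a basis $H_1=D,H_2,\dots,H_h$ of $H^2(X)=H^2(Z)$.

Let $\mathbb C[q]$ be the monoid ring of the integral classes $\beta$ in the Mori cone. Put $d=D\cdot\beta$ and $\partial_Hq^\beta=(H\cdot\beta)q^\beta$. Let $U$ be small quantum multiplication by $D$ on $H^{ev}(X)$, and set
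$$\Delta=\det(t-U),\qquad A=\mathbb C[q,t,\Delta^{-1}]\subset\widehat A=\mathbb C[t^{\pm1}][[q]].$$
Give $t$ weight $1$ and $q^\beta$ weight $d$. Setting $t=1$ recovers the usual coordinates.

For any target, let
$$J\gamma=\gamma+\sum_a\Big\langle\!\Big\langle\gamma,\frac{\phi_a}{-z-\psi}\Big\rangle\!\Big\rangle_0\phi^a$$
be the fundamental solution. Write $J^X=\sum q^\beta J_\beta$ at the origin, and put $(x)_m=\prod_{j\le m}(x-jz)/\prod_{j\le0}(x-jz)$. Define
$$I^Z_\gamma=\sum_\beta q^\beta t^{D/z-d-1}(D)_d\,J_\beta\gamma|_Z,\qquad I^Z_1=T^0\Big(1-\frac{\tau-\log q}{z}+O(z^{-2})\Big).$$
Thus $T^0$ is the fundamental period and $\tau=\sum\tau^iH_i$ is the mirror map. The special coordinates are $T^0$ and $T^i=T^0\tau^i$.

Let $F_g(\tau)$ be the genus $g$ potential of $Z$, including its classical terms. Put
$$\mathcal F_g=(T^0)^{2-2g}F_g\quad(g\ne1),\qquad \mathcal F_1=F_1-\Big(\frac{\chi(Z)}{24}-1\Big)\log T^0 .$$

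On $H^{ev}(Z)\otimes\widehat A$ we have
$$\nabla=d+d\tau\star,\qquad \varpi(v,w)=(-1)^{|v|}\int_Zv\cup w,\qquad \Omega=T^0\cdot1 .$$
The map $\partial\mapsto\nabla_\partial\Omega$ identifies the span of $\partial_t,\partial_{H_1},\dots,\partial_{H_h}$ with the Lagrangian $F=H^0\oplus H^2$. It sends the Euler field $t\partial_t+\partial_D$ to $-\Omega$. The subspace $L_\infty=H^4\oplus H^6$ is a flat Lagrangian complement of $F$.

Let $L,L'$ be Lagrangian complements of $F$. A functional $\theta$ on $F$ equals $\varpi(\theta_L,\cdot)$ for a unique $\theta_L\in L$. The *propagator* $S(L,L')\in\operatorname{Sym}^2F$ is the map $\theta\mapsto\theta_{L'}-\theta_L$.

For symmetric tensors $C_{g,n}$, let $(S*C)_{g,n}$ be the sum over stable graphs $\Gamma$ of type $(g,n)$, with $C$ at the vertices, $S$ on the edges, and weight $1/|\operatorname{Aut}\Gamma|$. Then $S*(S'*C)=(S+S')*C$. Let $f^{L_\infty}_{g,n}$ be the tensor of $n$-th derivatives of $\mathcal F_g$ in the special coordinates. The *BCOV Feynman sums* are
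$$f^L=S(L_\infty,L)*f^{L_\infty}.$$

If $L$ is flat, $f^L_{g,0}$ is the genus $g$ potential in the period frame $L$, and
$$df^L_{g,0}=f^L_{g,1}\qquad(g\ge2).\tag{1}$$
Indeed, differentiating a vertex adds a leg, and $\partial S=S\,f_{0,3}(\partial,\cdot,\cdot)\,S$ inserts a trivalent vertex on an edge; see [BCOV, CI].

### 1.3. Results

**Theorem A (Feynman rule).**

1. There is a $\nabla$-stable graded projective $A$-module $V$ with $V\otimes_A\widehat A=H^{ev}(Z)\otimes\widehat A$, on which $\varpi$ is perfect and $A$-valued. The sections $\nabla_t\Omega,\nabla_{H_i}\Omega$ form a basis of a Lagrangian direct summand $F\subset V$.
2. Let $L$ be a Lagrangian complement of $F$ in $V$. Then every $f^L_{g,n}$ has coefficients in $A$, with pole order $O(2g-2+n)$ along $\Delta=0$.
3. For $g\ge2$, $\mathcal F_g$ is a polynomial over $A$ in the $\binom{h+2}{2}$ entries of $S=S(L_\infty,L)$. It satisfies the holomorphic anomaly equations
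$$\frac{\partial\mathcal F_g}{\partial S}=-\frac12\Big(f^{L_\infty}_{g-1,2}+\sum_{0<g'<g}f^{L_\infty}_{g',1}\otimes f^{L_\infty}_{g-g',1}\Big).$$
All the $F_g$ converge on a common neighbourhood of the large radius limit.

Complements $L$ exist because $\operatorname{Spec}A$ is affine. They can be chosen homogeneous, and then $f^L_{g,0}$ has weight $2g-2$. The theorem includes regularity at $t=0$ wherever $\Delta\ne0$. For the quintic this is orbifold regularity.

**Theorem B (conifold gap).** Let $q_0$ be a point of the torus in $\operatorname{Spec}\mathbb C[q]$, and let $t_0$ be a simple eigenvalue of $U(q_0)$. Near $(q_0,t_0)$ the following hold.

1. The monodromy of $V$ is a transvection along a flat section $\delta$. The periods $\varpi(f,\Omega)$ of flat sections $f\in\delta^\perp$ are holomorphic, and $a=\varpi(\delta,\Omega)$ is a local equation of $\{\Delta=0\}$. We can normalize $\delta$, uniquely up to sign, by
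$$\varpi(\Omega,\nabla_t^3\Omega)=(\partial_ta)^3/a+\text{holomorphic}.$$
2. There are flat Lagrangians $L\ni\delta$ whose periods are local coordinates.
3. For every such $L$ and every $g\ge2$,
$$f^L_{g,0}=\frac{B_{2g}}{2g(2g-2)}\,a^{2-2g}+\text{holomorphic}.$$

The normalization of $a$ is the usual one, in which the prepotential has singular part $\frac12a^2\log a$.

**Corollary C.**

1. The Feynman rule and the conifold gap hold for all thirteen hypergeometric Calabi–Yau threefolds.
2. Suppose $\Delta$ is squarefree, as it is for every smooth toric Fano fourfold. Then the gap holds along every component of $\{\Delta=0\}$. For $g\geq2$, $F_g$ is determined by the lower genera and the finitely many invariants $N_{g,\beta}$ with $D\cdot\beta\le2g-2$.

At multiple eigenvalues we obtain only the linear pole bound of Theorem A. In particular, we do not recover the sharp bounds of [Lei] at the orbifold points of $Z_6,Z_8,Z_{10}$.

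### 1.4. Method and credit

We realize $Z$ as a torus-fixed component of a fivefold whose theory has a polynomiality property. This strategy comes from MSP theory [CGL, Lei]. Our fivefold is the deformation to the normal cone of $Z$, on which Fan and Lee [FL] also localized. Its polynomiality is a dimension count, and we never compute the contribution of the other fixed component.

The gap follows from a first-order differential equation for the polar part. Our decoupling of a point theory at the conifold parallels the cone-vertex argument of [CGYZ]. Here the point theory comes from an extension of Teleman's argument [Te] to theories that are not semisimple.

## 2. Formal preliminaries

### 2.1. Frames and polarizations

We use the language of [CI]. Let $N$ be a finitely generated projective module over a power series ring in $z$, with a perfect pairing $\langle\,,\rangle$. The model is $H[[z]]$ with $\langle v,w\rangle=(v(-z),w(z))$. Odd elements carry the usual signs.

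A *frame* is an isometry $H[[z]]\to N$. Frames exist: lift $N/zN$ to $N$, and multiply by $(G(0)^{-1}G(z))^{-1/2}$, where $G$ is the Gram matrix of the lift.

A *polarization* is a complement $P$ of $N$ in $N[z^{-1}]$ that is isotropic for $\operatorname{Res}_{z=0}\langle\,,\rangle$. A frame gives the polarization $z^{-1}H[z^{-1}]$. Each continuous functional $\theta$ on $N$ equals $\operatorname{Res}\langle\theta_P,\cdot\rangle$ for a unique $\theta_P\in P$. The map $\theta\mapsto\theta_{P'}-\theta_P$ is a symmetric bivector $E(P,P')$.

A *theory* on $N$ is a family of correlators $C^P_{g,n}$, $n\ge1$, satisfying $C^{P'}=E(P,P')*C^P$. They must vanish when the total $z$-order of the insertions exceeds $3g-3+n$.

A cohomological field theory (CohFT) $c$ gives a theory by $C(v_1,\dots,v_n)=\int c_{g,n}(v_1(\psi_1),\dots,v_n(\psi_n))$. For two frames with transition matrix $R$, and metric $\eta$,
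$$E=\frac{\eta^{-1}-(R^{-1}(z)\otimes R^{-1}(w))\eta^{-1}}{z+w}.$$
So a change of frame is Givental's $R$-action without translation.

A theory *splits* along an orthogonal sum $N_1\oplus N_2$ if its mixed correlators vanish for one, hence every, polarization $P_1\oplus P_2$. Each summand then carries a theory.

We use two elementary facts.

**(E)** A finitely generated isotropic submodule of $N[z^{-1}]$ that maps isomorphically onto a direct summand of $N[z^{-1}]/N$ lies in some polarization. Indeed, it prescribes $E(P,\cdot)$ on that summand, symmetrically by isotropy. Set the remaining block equal to zero.

**(F)** Let $\pi=z\partial_t+\bar\pi$ be compatible with the pairing. Suppose $N/zN$ is the sum of two submodules killed by coprime polynomials in $\bar\pi$. Then this decomposition lifts uniquely to a $\pi$-stable one, which is orthogonal. This is formal block diagonalization: the projector $\sum\Pi_kz^k$ is found recursively from $\Pi^2=\Pi$ and $[\bar\pi,\Pi_k]=-\partial_t\Pi_{k-1}$.

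### 2.2. From Givental's graphs to BCOV's

The following lemma is a multi-parameter form of the comparison in [CGL].

**Lemma 1.** Let $M=H[z]$ be graded, with $\deg z=1$. Suppose $H$ has degrees $0,1,2,3$, its pairing matches degrees $k$ and $3-k$, and $\Omega$ spans degree $0$. Consider a theory satisfying the string equation with unit $\Omega$, whose $n$-point correlators vanish unless the degrees of the insertions sum to $n$.

In a graded frame, restrict the correlators to the degree one part $M_1$. In genus one, add the derivatives of $\log(1-b)$ at $0$, where $b$ is the coefficient of $z\Omega$. The resulting tensors for two graded frames are related by the graph sum with the $M_1\otimes M_1$ block of $E$.

*Proof.* Up to a constant isometry, the frames differ by $\exp r$, where $r=\sum_{k=1}^3r_kz^k$ and $r_k$ lowers degree by $k$. Since $r\Omega=0$, the string equation is preserved. It therefore suffices to work to first order in $r$.

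Let $\mathcal Z(\mathbf t)=\exp\sum\hbar^{g-1}C_{g,n}(\mathbf t,\dots,\mathbf t)/n!$. Its variation is
$$\dot{\mathcal Z}=\Big(-\partial_{r\mathbf t}+\frac\hbar2\partial_E^2\Big)\mathcal Z,\qquad E=\frac{(r(z)\otimes1+1\otimes r(w))\eta^{-1}}{z+w}.$$
As $E$ has total degree $2$, we have $E=S+\Omega\otimes v+v\otimes\Omega$ with $S\in\operatorname{Sym}^2M_1$ and $v\in M_2$.

Let $o\in H$ be dual to $\Omega$. Pairing the first factor of $E$ with $o$ gives $(r(w)-r(-z))o/(z+w)$. Its $z^0$ and $z^1$ coefficients show that $v=r(z)o/z$ and $S(db)=-[v/z]_+$. For $\mathbf t=x+bz\Omega\in M_1$ we also have $(v(0),x)=db(r\mathbf t)$.

Differentiating the string equation along $v$ and restricting to $M_1$ gives
$$\hbar(1-b)\partial_\Omega\partial_v\mathcal Z=\big(\hbar\partial_{[v/z]_+}+(v(0),x)\big)\mathcal Z=\big(-\hbar\partial_{S(db)}+db(r\mathbf t)\big)\mathcal Z .$$
Hence $(1-b)\dot{\mathcal Z}=(-\partial_{r\mathbf t}+\frac\hbar2\partial_S^2)\big((1-b)\mathcal Z\big)$ on $M_1$. ∎

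### 2.3. Splitting off a simple eigenvalue

Write $\mathrm{ft}$ for the forgetful map.

**Proposition 2.** Let $c$ be a CohFT with flat unit on $H$, over an algebraically closed field $K$ of characteristic zero. Let the unit vector $e_0$ span a one-dimensional factor of the Frobenius algebra $H$. There is $e\in e_0+zH[[z]]$, with $\langle e,e\rangle=1$, such that:

1. The theory splits along $K[[z]]e\oplus e^\perp$.
2. Write $\langle e,1\rangle=\ell_0\exp(-\sum_{j\ge1}s_jz^j)$. In the frame $e$, the first summand is given by the classes $\ell_0^{2-2g-n}\exp(\sum s_j\kappa_j)$.
3. Suppose a derivation $\partial$ of $K$ satisfies $\partial c_{g,n}=\mathrm{ft}_*c_{g,n+1}(\dots,\vartheta)$. Put $\nabla=\partial-z^{-1}\vartheta\star$. Then $z\nabla e\in Ke$.

*Proof.* Write $H=H_s\oplus H_n$, where $H_s$ is the sum of the one-dimensional factors. The handle element $\alpha$ is invertible on $H_s$ and nilpotent on $H_n$. Call a class *mixed* if it has inputs from both summands. We find an $R$-matrix whose unit-preserving action kills all mixed classes. Teleman's classification [Te], applied to $H_s$, then gives (1) and (2).

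Suppose the mixed classes vanish in real cohomological degree less than $m$, where $m\ge1$. Let $\Theta$ be their degree $m$ part. On a boundary stratum, every term of the gluing formula has a mixed vertex. So $\Theta$ restricts to a sum of terms with $\Theta$ at one vertex and degree zero classes at the others.

For $g\gg m$, the cohomology of $\mathcal M_{g,n}$ in degrees $\le m$ is freely generated by the $\psi_i$ and $\kappa_j$ [Lo1, MW]. Consider the circle bundle around a separating divisor with two smooth sides of large genus. Restriction to it sends $\kappa_j$ to $\kappa_j'+\kappa_j''$, and is injective in these degrees.

*Step 1: two points.* Take $v\in H_s$ and $w\in H_n$, and use the divisor separating the two markings. By nilpotence, $\Theta_{g_1+g_2,2}(v,w)$ restricts to $\Theta_{g_2,2}(\alpha^{g_1}v,w)$. This involves neither $\psi_1$ nor the $\kappa_j'$. Hence on $\mathcal M_{g,2}$, for large $g$, the class vanishes if $m$ is odd. If $m=2k$, it equals $(\alpha^gv,rw)\psi_2^k$ for some $r:H_n\to H_s$ independent of $g$.

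Acting by $\exp(rz^k-r^*(-z)^k)$ cancels this class and changes nothing in lower degree. So we may assume $\Theta=0$ on $\mathcal M_{g,2}$ for large $g$.

*Step 2: smooth curves of large genus.* Use a divisor on which one input from $H_n$ lies alone on one side. Both terms of the restriction vanish, one by Step 1 and the other by nilpotence. Thus $\Theta=0$ on $\mathcal M_{g,n}$ for large $g$.

*Step 3: all stable curves.* Induct on $3g-3+n$, with the first input in $H_s$. Take $G$ large. Consider the open set in $\overline{\mathcal M}_{g+G,n}$ whose dual graphs arise from stable graphs of type $(g,n)$ by adding $G$ to the genus of the vertex carrying marking 1. Stratify it by the type of this distinguished component and of the connected components of its complement.

The strata are finite quotients of products $\mathcal M_{g',n'}\times\prod\overline{\mathcal M}_{g_j,n_j}$ with $g'\ge G$. The class $\Theta$ vanishes on each, by Step 2 and induction. The normal Euler classes are products of factors $-\psi'-\psi''$, with $\psi'$ on the distinguished component. They are therefore not zero divisors in the relevant degrees. The Gysin sequences show that $\Theta$ vanishes on the whole open set.

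Now restrict to the circle bundle around $\overline{\mathcal M}_{g,n}\times\mathcal M_{G,2}$. We obtain the pullback of $\Theta_{g,n}(\alpha^Gv_1,v_2,\dots)$. This pullback is injective in degree $m$, because the Euler class of the circle bundle involves a free generator of the second factor. So $\Theta_{g,n}=0$. The successive $R$-matrices converge $z$-adically, which proves (1) and (2).

*Step 4: flatness.* For $v_i\in zH[[z]]$, comparing $\psi_i$ with $\mathrm{ft}^*\psi_i$ gives
$$\partial\,c_{g,n}(v_1,\dots,v_n)=\sum_ic_{g,n}(\dots,\nabla v_i,\dots)+\mathrm{ft}_*c_{g,n+1}(v_1,\dots,v_n,\vartheta).$$
Restrict to $\mathcal M_{g,n}$ with $g$ large. Only one-vertex graphs contribute, since each $v_i$ is divisible by $\psi_i$.

Take the inputs $(ze,ze,zw)$ with $w\perp e$. Every term is mixed except $c_{g,3}(ze,ze,z\nabla w)$. Hence $\nabla w\perp e$, and so $\nabla e=(u/z+\rho(z))e$ with $u\in K$. The power series $\rho$ is odd because $\langle e,e\rangle=1$.

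Now take the single input $ze$. All terms except a nonzero multiple of $\psi\rho(\psi)$ have degree at most one in $\psi$. Hence $\rho=0$. ∎

## 3. The deformation to the normal cone

Let $Y=\operatorname{Bl}_{Z\times0}(X\times\mathbb A^1)$, with $\mathbb C^*$ acting on $\mathbb A^1$ with weight $\lambda$. The fixed components are the proper transform $X_0$ of $X\times0$ and a copy of $Z$. The normal bundle of $Z$ has Chern roots $\lambda$ and $D-\lambda$.

Put $p=[X_0]$ and $\xi=p+D=c_1(Y)$. The class $\xi$ is nef, $p|_Z=0$, and $p|_{X_0}=\lambda-D$. A curve class over $\beta$ with $p$-degree $k$ is given the Novikov monomial $q^\beta y^k=Q^\beta y^{k+d}$.

Set $\lambda=-1$. Multiply the genus $g$ classes of $Y$ by $(-1)^{1-g}$, and the pairing by $-1$. Put
$$t=1-y,\qquad \mathcal B_0=\mathbb C[y][[Q]],\qquad \mathcal B=\mathcal B_0[(y\Delta)^{-1}]\subset\mathbb C((y))[[Q]].$$

**Lemma 3.** The CohFT of $Y$ is defined over $\mathcal B_0$. Every weighted homogeneous element of $\widehat A$ that lies in $\mathcal B$ lies in $A$.

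*Proof.* The moduli space of stable maps is proper over $\overline{\mathcal M}_{g,n}\times\mathbb A^1$. In $\xi$-degree $m$ its virtual dimension is $2-2g+n+m$. For fixed insertions and large $m$, the equivariant pushforward has dimension greater than that of the target, so it vanishes.

For the second claim, suppose $(y\Delta)^j\varphi\in\mathcal B_0$. By homogeneity, each $Q^\beta$-coefficient is a constant times a monomial in $y$ and $t$. The exponent of $t$ must be nonnegative. So $\Delta^j\varphi$ is a polynomial in $q,t$. ∎

### 3.1. Genus zero

The variety $Y$ is a hypersurface of class $\xi$ in $\mathbb P(\mathcal O\oplus\mathcal O(D))\times\mathbb A^1$. The two sections of this bundle have classes $p$ and $\xi-\lambda$. By Brown's theorem [Br] and quantum Lefschetz [CG, CCIT], the corresponding hypergeometric modification of the big $J$-function of $X$ lies on Givental's cone of $Y$.

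Explicitly, for $\gamma\in H^{ev}(X)$ put
$$I_\gamma=\sum_{\beta,\ k\ge-d}q^\beta y^k\,J_\beta\gamma\ \frac{(\xi)_{k+d}}{(p)_k\,(\xi-\lambda)_{k+d}} .$$
Then $-zI_1$ lies on the cone, and all the $I_\gamma$ are tangent there.

At $z=\infty$ we have $I_1=1-\tau_Y/z+\cdots$, where $\tau_Y$ is a $\mathbb C[[Q]]$-combination of $p$ and $y\cdot1$. From now on we take the theory of $Y$ at $\tau_Y$. By the divisor equation it is still defined over $\mathcal B_0$. We have
$$I_\gamma=J^Yi_\gamma,\qquad i_1=1,$$
with $i_\gamma$ polynomial in $z$. It is also polynomial in $y$, by homogeneity before specializing $\lambda$.

Let $\nabla$ be the quantum connection of $Y$, with the sign convention of Proposition 2. In the coordinates $(q,t)$ put $\pi=z\nabla_t$ and $\widehat H=-z\nabla_H$. On $I$-functions, $y\pi$ acts as $p-zy\partial_y$, and $\widehat H$ acts as $H-z\partial_H$. Let $\bar\pi$ be the reduction of $\pi$ modulo $z$.

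**Lemma 4.** The sections $i_\gamma$ and $y\pi i_\gamma$ generate $H^{ev}(Y)\otimes\mathcal B_0[[z]]$. Writing $H\star\gamma=\sum q^\beta(H\star\gamma)_\beta$ on $X$, we have
$$\widehat Hi_\gamma=\sum_\beta q^\beta\pi^d\,i_{(H\star\gamma)_\beta},\tag{2}$$
$$\pi(y\pi+t)\,i_\gamma=(1-\pi)\widehat D\,i_\gamma.\tag{3}$$

*Proof.* The restriction $H^{ev}(X)\to H^{ev}(Z)$ is onto by the Lefschetz theorems. So the even equivariant cohomology of $Y$ has a basis consisting of classes $\gamma$ and $p\gamma'$. The determinant of the corresponding sections $i_\gamma,y\pi i_{\gamma'}$ has degree zero in $\lambda,y,z$. It thus lies in $\mathbb C[[Q]]$, and it equals $1$ at $Q=0$.

Equation (2) follows termwise from the quantum differential equation of $X$ and the identity $y^d\pi^d=\prod_{j=0}^{d-1}(y\pi+jz)$.

Put $\widehat\xi=y\pi+\widehat D$. The ratio of successive terms in $k$, together with $p(\xi-\lambda)=0$, gives $\pi(\widehat\xi+1)I_\gamma=(\widehat\xi-z)I_\gamma$. This is (3). ∎

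### 3.2. Localization

For $W=Z,X_0$, let $J^W$ refer to the theory twisted by the inverse Euler class of the normal bundle.

**Lemma 5.** Over $\mathbb C[[Q,y]]$ there are points $\tau_W\in H^{ev}(W)$ and a frame $R$ with
$$J^Yv|_W=J^W(\tau_W)\,(R^{-1}v)_W .$$
In this frame, the theory of $Y$ is the direct sum of the twisted ancestor theories of the $W$ at $\tau_W$, translated by $z(1-R^{-1}1)_W$.

*Proof.* This is Givental's argument, as in [CGT, CGL, Lei]. The compact one-dimensional orbit closures are the fibres of the exceptional divisor. Their tangent weights have constant sign along each fixed component. So fixed stable maps are described by the usual localization graphs.

Call a vertex essential if one of its components survives stabilization. The ancestor classes are pulled back from the essential vertices. The rest of the curve consists of genus zero trees of three kinds: tails, trees carrying one marking, and trees joining essential vertices.

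Expand all series at $z=0$. Consider a genus zero series with an insertion $1/(-z-\psi)$. Its nonnegative part comes from graphs in which that marking lies at the end of an orbit, and there the insertion is the node-smoothing factor. So the three kinds of trees contribute the descendant insertions
$$\mathbf t=z-[zJ^Y1]_+,\qquad[J^Y\gamma]_+,\qquad\Big[\frac{\eta^{-1}-(J^Y(z)\otimes J^Y(w))\eta^{-1}}{z+w}\Big]_{++}.$$

The same computation in genus zero shows that $-zJ^Y1|_W$ is the point over $\mathbf t$ of the twisted cone of $W$, and that $J^Y\gamma|_W$ is tangent there. This tangent space is $J^W(\tau_W)H(W)[[z]]$ for some $\tau_W$ [CG]. Hence $R^{-1}=(\bigoplus J^W)^{-1}J^Y$ has no pole in $z$.

The Kontsevich–Manin formula at $\tau_W$ [CG, Appendix 2] converts a descendant insertion $f$ into the ancestor insertion $[(J^W)^{-1}f]_+$. It turns $\mathbf t-\tau_W$ and the other two insertions into $z(1-R^{-1}1)$, $R^{-1}\gamma$ and $E$. The first is divisible by $z$, so ancestors taken before and after forgetting the tails agree. ∎

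Let $\Lambda=R(H^*(Z)[[z]])$, with orthogonal projector $\Pi$. It is stable under $z\nabla$. Filter $\Lambda$ by *degree*, where $R(\gamma z^j)$ has degree $|\gamma|+j$ and scalars have degree zero. The odd part starts in degree $3/2$, since $H^1(Z)=0$.

We call $\pi^ji_\gamma$, or its projection to a summand, a *generator of level* $j+|\gamma|$.

**Lemma 6.**

1. A generator $\Pi\pi^ji_\gamma$ has degree at least its level. Its part $m_{\gamma,j}$ of that degree has weighted homogeneous coefficients in $\widehat A$, and $m_{1,0}=\Omega$. The induced connection on leading terms is $d-z^{-1}d\tau\star$.
2. A correlator of $\Lambda$ with insertions of degrees at least $k_1,\dots,k_n$ vanishes if $\sum k_i>n$. If $\sum k_i=n$, it equals $(T^0)^{2-2g-n}$ times the untwisted ancestor correlator of the leading terms, taken at $\tau$.

*Proof.* On $Z$ we have $(p)_k=k!(-z)^k$ for $k\geq0$, and the terms with $k<0$ vanish. Also $(\xi+1)_{k+d}=1$ up to higher degree. The binomial series gives
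$$\sum_{k\ge0}\frac{y^k(D-dz)_k}{k!(-z)^k}=t^{D/z-d-1}.$$
Hence $I_\gamma|_Z=I^Z_\gamma$ up to terms of degree greater than $|\gamma|$. In particular $\tau_Z$ has no $H^0$-component, since such a component would produce terms of negative degree.

The space $\overline{\mathcal M}_{g,n}(Z,\beta)$ has virtual dimension $n$. With our signs, the twisting class is $1$ plus higher-degree terms. So $J^Z(\tau_Z)$ preserves the filtration. Its leading part is the untwisted fundamental solution at the $H^2$-component of $\tau_Z$. Comparison with $I^Z_\gamma$ identifies this component with $\tau-\log q$ and proves (1).

The same dimension count proves (2). The only part of the translation that contributes is $(1-T^0)z\cdot1$, and the dilaton equation sums it to the stated factor. ∎

**Lemma 7.** The operator $\bar\pi$ is nilpotent on $\Lambda/z\Lambda$. On the even part of the complementary summand it is conjugate to $(U-t)(U+y)^{-1}$. Consequently $\Lambda$ and its theory are defined over $\mathcal B$.

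*Proof.* On $\Lambda$, the operator $\bar\pi$ raises degree. On the other summand, $y\bar\pi\equiv-1-D$ modulo $(Q,y)$. So $\bar\pi$ is invertible there, and $\gamma\mapsto\bar\pi^{-|\gamma|}i_\gamma$ is an isomorphism from $H^{ev}(X)$ onto the even part modulo $z$. By (2) and (3), it intertwines $U$ with $(y\bar\pi+t)/(1-\bar\pi)$. This gives the stated formula.

The matrix $U+y$ is conjugate to $y(1+U(Q))$, so it is invertible over $\mathcal B$. The matrix $U-t$ is invertible because $\Delta$ is. The characteristic polynomial of $\bar\pi$ on the even part therefore has two coprime factors over $\mathcal B$. Since $\bar\pi$ is multiplication by an algebra element, this polynomial kills the odd part too. Now apply (F) and Lemma 3. ∎

## 4. Proof of Theorem A

Let $M$ be the graded $A[z]$-module generated by the $m_{\gamma,j}$.

The pairing of generators of $\Lambda$ of levels $k$ and $l$ lies in $\mathcal B[[z]]$ and has $z$-order at least $k+l-3$. Its term of that order is the pairing of the leading terms. By Lemma 3, the pairing on $M$ takes values in $A[z]$. The same argument applies to $\langle m,z\nabla m'\rangle$ for $m,m'\in M$.

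**Lemma 8.** At each closed point of $\operatorname{Spec}A$, there are $2h+2$ generators whose leading terms have Gram determinant $f\in A$ nonzero at that point. They can be taken to be $1$, $\pi1$, $i_{H_2},\dots,i_{H_h}$, then $h$ generators of level $2$, and one of level $3$.

*Proof.* Let the point be $(q_0,t_0)$. Specialize $\mathcal B\to\mathbb C((\varepsilon))$ by $q^\beta\mapsto\varepsilon^dq_0^\beta$ and $t\mapsto\varepsilon t_0$. This is well defined because $D$ is ample. Then $\Lambda^{ev}/z$ becomes a Frobenius algebra of dimension $2h+2$.

Let $\Gamma^k$ be the span of the generators of level at least $k$. We have $\Gamma^k\perp\Gamma^{4-k}$ and $\bar\pi\Gamma^k\subset\Gamma^{k+1}$. Relations (2) and (3) give $i_D\equiv t\bar\pi$ modulo $\Gamma^2$. So $\Gamma^0/\Gamma^2$ is spanned by the $h+1$ elements $1,\bar\pi,i_{H_2},\dots,i_{H_h}$. Since $\Gamma^2$ is isotropic, these form a basis and $\Gamma^2$ is Lagrangian.

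It follows that $(\bar\pi\Gamma^2,1)=(\Gamma^2,\bar\pi)\ne0$. Thus $\Gamma^3$ is the line $(\Gamma^1)^\perp$, and $\Gamma^4=0$. Choose generators adapted to this flag. Their Gram matrix is block antitriangular. Its antidiagonal blocks are those of the leading terms, so its determinant is $f$. As $f$ is weighted homogeneous, $f(q_0,t_0)\ne0$. ∎

After inverting $f$, these generators form a filtered basis of $\Lambda^{ev}$. Their leading terms form a basis of $M$, and $z\nabla$ preserves $M$, because all coefficients are computed by the pairing. Putting $V=M/(z+1)$ proves part (1). The image of $M_1$ is $F$.

Orthonormalize the basis as in §2.1. This gives a filtered frame of $\Lambda^{ev}$ over $\mathcal B[f^{-1}]$, whose leading part is a graded frame of $M[f^{-1}]$. Choose any frame over $\mathcal B$ for the odd part.

The propagator from $R$ to this frame has total degree at least $2$. Its degree $2$ part is the propagator between the two graded frames. Therefore the vanishing in Lemma 6(2) persists. The correlators of total degree $n$ are those of the graded theory of $Z$ in the new graded frame.

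These correlators lie in $\mathcal B[f^{-1}]$ by Lemma 7. They are also weighted homogeneous elements of $\widehat A[f^{-1}]$. By Lemma 3 they lie in $A[f^{-1}]$. The dilaton equation gives the same conclusion for $n=0$.

In the original frame, the tensors of Lemma 1 are $f^{L_\infty}$, by the divisor and dilaton equations. At $z=-1$, the degree one part of a graded polarization is a Lagrangian complement of $F$, and the $M_1\otimes M_1$ block of $E$ is the propagator of §1.2. So Lemma 1 shows that $f^{L'}$ has coefficients in $A[f^{-1}]$ for one complement $L'$ defined over that ring. The same then holds for $f^L=S(L',L)*f^{L'}$. The sets $\{f\ne0\}$ cover $\operatorname{Spec}A$, so $f^L$ has coefficients in $A$.

For the pole bound, the recursion in (F) and the orthonormalization produce $z^k$-coefficients with denominators $(y\Delta f)^{O(k+1)}$. A contributing graph has at most $3g-3+n$ edges, and its total $\psi$-degree is at most $3g-3+n$. Its denominator is therefore $(y\Delta f)^{O(2g-2+n)}$. This proves (2).

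Finally, $\mathcal F_g=((-S)*f^L)_{g,0}$. Differentiating in $S$ cuts an edge, which gives the anomaly equations. The series $I^Z_\gamma$ converge near $q=0$, being formal solutions of an algebraic connection with logarithmic poles there. Hence $\tau$ and $S$ converge, on a domain independent of $g$. This proves (3). ∎

## 5. Proof of Theorem B

### 5.1. The local setting

It suffices to work on each line $q=\text{const}$ near the given point. A holomorphic function on the complement of a smooth divisor extends if it extends on every line of a transversal family.

Let $\Bbbk$ be an algebraic closure of $\mathbb C((\varepsilon))$. Put $\mathcal O=\Bbbk[[s]]$ and $K=\Bbbk((s))$. Specialize
$$q^\beta=\varepsilon^dq_0^\beta,\qquad t=u+s,\qquad u=\varepsilon t_0 .$$
This maps $\mathcal B_0[y^{-1}]$ to $\mathcal O$ and $\mathcal B$ to $K$. By weighted homogeneity, our statements on this formal line are equivalent to those on the complex line through $(q_0,t_0)$.

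By Lemma 7, exactly one eigenvalue of $\bar\pi$ on the even part outside $\Lambda$ vanishes at $s=0$. It is simple and equals $\pi_c=-s/(1-s)$. The corresponding factor of the algebra has no odd part: products of odd elements are nilpotent, so the pairing would vanish on them.

By (F), the generalized kernel of $\bar\pi$ at $s=0$ lifts to a flat summand $N$ over $\mathcal O[[z]]$. Proposition 2 and the uniqueness in (F) give
$$N_K=\Lambda\oplus K[[z]]e,\qquad \pi e=\pi_ce .$$
At first $e$ is defined over $\overline K$. The proof of Lemma 9 shows that it is defined over $K$.

The theory of $Y$ splits along $\Lambda$, along $e$, and along their common complement. In particular, $N$ carries a theory defined over $\mathcal O$. We call objects defined over $\mathcal O$ *regular*.

Write $1$ for the projection of the unit to $N$, and put $\ell=\langle e,\cdot\rangle$. The degree of an element of $N$ means the degree of its $\Lambda$-component.

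Let $\mathbb F^k\subset\Lambda^{ev}[z^{-1}]$ consist of the elements of degree at least $k$. It is $\nabla$-stable, and
$$\langle\mathbb F^k,\mathbb F^l\rangle\subset z^{k+l-3}K[[z]].$$
Taking leading terms and setting $z=-1$ gives an isomorphism $f\mapsto\bar f$ from $\mathbb F^1/\mathbb F^2$ to $V_K$. Under it, $\operatorname{Res}\langle f,f'\rangle=\varpi(\bar f,\bar f')$.

### 5.2. The vector $e$

For a uniformizer $\sigma$ of $\mathcal O$, put
$$G_n=e^{z\partial_x^2/2}x^n\big|_{x=\sigma},\qquad \varphi=G_{-1}=\sum_{j\ge0}\frac{(2j-1)!!\,z^j}{\sigma^{2j+1}},\qquad \varphi^-=\varphi|_{z\to-z}.$$
A prime on a scalar will denote $\partial_\sigma$. We have
$$G_{n+1}=\sigma G_n+nzG_{n-1},\qquad z\varphi'+\sigma\varphi=1 .$$
We measure *order* by giving $\sigma$ order $1$ and $z$ order $2$.

**Lemma 9.** There are a uniformizer $\sigma$, a constant $c\in\Bbbk^*$, and $\nu,\tilde\delta\in z^{-1}N^{ev}$ such that
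$$\nabla_\sigma e=\frac\sigma z\,e,\qquad e=\nu+\varphi^-\tilde\delta .$$
For a generator $w$ of level $k$, we have $\langle\tilde\delta,w\rangle\in z^{k-1}\mathcal O[[z]]$. If $k\ge1$, then $\langle\nu,w\rangle\in\mathcal O[[z]]$. Up to terms of higher order,
$$\ell(1)=cG_{-2},\qquad \mathbf a:=z\langle\tilde\delta,1\rangle=c\sigma,\qquad z\langle\nu,1\rangle=-c .$$

*Proof.* Eliminating $\widehat D$ from (2) and (3) gives a system in $t$ alone:
$$\pi(y\pi+t)i_\gamma=(1-\pi)\sum_\beta q^\beta\pi^di_{(D\star\gamma)_\beta}.\tag{4}$$

*A formal solution.* Let $\mu\gamma=(|\gamma|-2)\gamma$. Let $\rho_0$ be an eigencovector of $U$ for $u$. It is proportional to the pairing with an idempotent spanning a one-dimensional factor, so $\rho_0(1)\ne0$. The recursion
$$\rho_j\circ(u-U)=\rho_{j-1}\circ(\mu-j+1)$$
is solvable. For $j=1$ this holds because $\mu$ is skew. For $j>1$, adjust $\rho_{j-1}$ by a multiple of $\rho_0$. Then
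$$\Phi_\gamma=\zeta^{|\gamma|-2}e^{-u\zeta/z}\sum_j\rho_j(\gamma)(z/\zeta)^j$$
satisfies $-z\zeta\partial_\zeta\Phi_\gamma=\sum q^\beta\zeta^d\Phi_{(D\star\gamma)_\beta}$. Consider
$$\Psi_\gamma=\int e^{-y\zeta/z}(1-\zeta)^{-1-1/z}\,\Phi_\gamma\,d\zeta,$$
defined by formal stationary phase at the critical point $\zeta=\pi_c$. The operator $z\partial_t$ multiplies the integrand by $\zeta$. Integration by parts shows that $\Psi$ solves (4), with $\pi=z\partial_t$.

The phase is $s\zeta+\zeta^2/2+\zeta^3/3+\cdots$. By the Morse lemma it equals $\sigma x-x^2/2$, where $x/\zeta$ and $\sigma/s$ are units. So for $k=j+|\gamma|$,
$$(z\partial_t)^j\Psi_\gamma=e^{\sigma^2/2z}\cdot e^{z\partial_x^2/2}\mathsf f\big|_{x=\sigma},\qquad \mathsf f\in x^{k-2}\,\Bbbk[[\sigma,x,z/x]].\tag{5}$$
For $k=0$ the coefficient of $x^{-2}$ is nonzero. Differentiating the critical value gives $\partial_t(\sigma^2/2)=\pi_c$, which is the stated equation for $e$.

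*Uniqueness.* The functions $e^{\sigma^2/2z}\ell(i_\gamma)$ also solve (4). Let $\mathcal G$ be the module generated over $\overline K[[z]]$ and $\pi$ by the pairs $(\Psi_\gamma,e^{\sigma^2/2z}\ell(i_\gamma))$. It is free of rank at most two over $\overline K[[z]]$. On $\mathcal G/z\mathcal G$, the only eigenvalue of $\pi$ is $\pi_c$.

As in Lemma 7, (4) gives a map $H^{ev}(X)\otimes\overline K\to\mathcal G/z\mathcal G$ intertwining $U$ with $(y\pi+t)/(1-\pi)$. Its image is $\pi$-stable, so it is onto. The only eigenvalue on the target is $u$, which is simple for $U$. So $\mathcal G$ has rank one.

The two solutions are therefore proportional. Their ratio is independent of $t$, since $\mathcal G$ is $\pi$-stable. Taking $\gamma=1$ shows that it is a unit of $\Bbbk[[z]]$. Thus (5) also describes $\ell$ on the generators.

*Decomposition.* The recursion for $G_n$ gives
$$z^nG_{-n-1}=P_n\varphi+P^*_n\qquad(n\ge0),$$
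where $P_n,P_n^*\in\mathbb Q[\sigma,z]$ are homogeneous of orders $n$ and $n-1$. For $n\ge0$, $G_n$ is a polynomial. So the monomial $x^{k-2}x^i(z/x)^j$ contributes either a polynomial or $z^{i+k-1}(P_n\varphi+P_n^*)$, where $n=j-i-k+1$. These contributions converge by order.

Finally, $1$ and $\varphi$ are linearly independent over $\mathcal O[[z]]$. Otherwise, taking lowest-order parts would make the divergent series $\varphi$ rational. So $\ell=\langle\nu,\cdot\rangle+\varphi\langle\tilde\delta,\cdot\rangle$ for well-defined $\nu,\tilde\delta$, with the stated bounds. The leading terms follow from $zG_{-2}=\sigma\varphi-1$. ∎

Comparing the coefficients of $1$ and $\varphi^-$ in the equation for $e$ shows that $\nabla_\sigma\tilde\delta=0$. Then $\ell(\tilde\delta)$ is killed by $z\partial_\sigma+\sigma$, so it vanishes. Together with $\ell(e)=1$, this gives
$$\langle\tilde\delta,\tilde\delta\rangle=\langle\nu,\tilde\delta\rangle=0,\qquad\langle\nu,\nu\rangle=1 .$$
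The bounds in Lemma 9 show that $\tilde\delta\in\mathbb F^2$.

Let $\delta\in V_K$ be the leading term of $\tilde\delta/z$. Its period $a$ equals $\mathbf a|_{z=0}=c\sigma+\cdots$ up to a sign, which we ignore. Put $\mathsf h=-z\nabla_\sigma1\in N$. Then $\langle\tilde\delta,\mathsf h\rangle=-\mathbf a'$ is a unit.

### 5.3. Proof of parts (1) and (2)

*Invariant sections.* Let $W=N[z^{-1}]\cap\mathbb F^1$. By the independence of $1$ and $\varphi$, $W[z^{-1}]$ is the orthogonal complement of $\nu,\tilde\delta$ in $N^{ev}[z^{-1}]$. So $W$ is a finitely generated torsion-free $\Bbbk[[\sigma,z]]$-module of rank $2h+1$.

The module $W$ is stable under $\nabla_\sigma$ itself. The Taylor projector $\sum(-\sigma)^n\nabla_\sigma^n/n!$ therefore shows that it has a basis of flat sections. Since $W\cap\mathbb F^2=zW$, their leading terms form a flat basis of $\delta^\perp$. Hence:

> Every flat section of $\delta^\perp$ lifts to a regular flat section in $\mathbb F^1$.

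In particular, its period and the differential of its period are regular.

*Monodromy.* Subtract a multiple of $\nu$ from $-\mathsf h/\mathbf a'$ to obtain a regular $w$ with $\langle\tilde\delta,w\rangle=1$ and $\langle\nu,w\rangle=0$. Its $\Lambda$-component $w_\Lambda=w-\varphi e$ lies in $\mathbb F^1$, and
$$\nabla_\sigma w_\Lambda=(\nabla_\sigma w-\nu/z)-\varphi^-\tilde\delta/z .$$
The bracket lies in $W$. So the remaining flat section of $V$ is $\bar w_\Lambda+\delta\log\sigma$, plus a regular combination of the invariant ones.

Thus $V$ has a regular singularity, with monodromy $f\mapsto f-2\pi i\,\varpi(\delta,f)\delta$. This formula determines $\delta$ up to sign. Hence $\delta$ is defined over $\mathbb C$ and is the same on all nearby lines.

*Normalization.* The correlator $C_{0,3}(\mathsf h,\mathsf h,\mathsf h)$ of $N$ is regular. Its $e$-part is $-\sigma^3\ell_0^2=-c^2/\sigma+O(1)$. Its $\Lambda$-part is $\varpi(\Omega,\nabla_\sigma^3\Omega)$. The latter is therefore $(a')^3/a+O(1)$, which proves (1).

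*Period coordinates.* Modulo elements of degree at least $2$, $N^{ev}$ is spanned over $\mathcal O$ by $1$ and the $h+1$ elements $z\nabla_\partial1$.

Suppose $f\in W$ is flat and the period of $\bar f$ has zero differential at $\sigma=0$. Then, modulo $\sigma$, the polar part of $f$ is a constant multiple of that of $\nu$. For two such sections, $\langle f_1-c_1\nu,f_2-c_2\nu\rangle=\langle f_1,f_2\rangle+c_1c_2$ has no pole. So $\varpi(\bar f_1,\bar f_2)=0$.

The sections of $\delta^\perp$ whose periods have zero differential thus form an isotropic subspace. It does not contain $\delta$. Choose a Lagrangian $L/\delta\subset\delta^\perp/\delta$ meeting its image trivially. Then the periods of $L$ are coordinates, which proves (2).

### 5.4. Decoupling

Fix $g\ge2$ and any $L$ as in (2). Lift a basis of $L$ to flat sections $f_0,\dots,f_h\in W$. Arrange that $f_h=\tilde\delta/z$ and that the period of $\bar f_0$ is a unit.

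The span $\mathcal A$ of $f_0,\dots,f_h,zf_0$ is isotropic for the residue pairing. The $f_i$ pair invertibly with the elements $z\nabla_\partial1$. The element $zf_0$ kills these and pairs with $1$ to a unit. So the $h+2$ polar parts are independent modulo $\sigma$. Over $K$, the common kernel of the corresponding functionals is
$$\Lambda^{>1}\oplus K[[z]]e,\tag{6}$$
where $\Lambda^{>1}$ consists of the elements of degree greater than $1$, including all odd elements.

*A polarization of $\Lambda$.* The flag $\langle\bar f_0\rangle\subset L\subset\bar f_0^\perp$ is opposite to $\langle\Omega\rangle\subset F\subset\Omega^\perp$. So it defines a graded frame of $M_K$, whose polarization contains the leading terms of $\mathcal A$. Lift this to a filtered frame of $\Lambda$. By (E), a correction of total degree greater than $2$ gives a polarization $P_\Lambda\supset\mathcal A$.

The vanishing in Lemma 6(2) holds for $P_\Lambda$. By Lemma 1,
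$$C^{P_\Lambda}_{g,1}(v)=f^L_{g,1}(\bar v)\qquad\text{for } v\in\Lambda\cap\mathbb F^1 .$$

*A regular polarization of $N$.* The polar parts of $\nu$ and $\tilde\delta$ are multiples of that of $zf_0$. So there are $b_1,b_2\in\mathcal O$ with
$$\nu_1=\nu-b_1zf_0\in N,\qquad \tilde\delta-b_2zf_0\in N .$$
Enlarge $\mathcal A$ by $z^{-k}\nu$ for $1\le k\le3g$, and by $z^{-k}\tilde\delta$ for $2\le k\le3g$. The span is still isotropic.

Its polar parts are still independent modulo $\sigma$. To see this, suppose a combination lies in $N$ modulo $\sigma$. Pairing with $\nu_1$ shows that the coefficients of the $z^{-k}\nu$ vanish. Pairing with $\mathsf h$ then removes the $z^{-k}\tilde\delta$, since $\langle\mathsf h,\mathcal A\rangle$ has at most simple poles.

By (E), there is a regular polarization $P$ containing this span.

Let $E$ be the propagator from $P_\Lambda\oplus z^{-1}K[z^{-1}]e$ to $P$. Both polarizations contain $\mathcal A$, so both factors of $E$ lie in (6). Moreover, for $1\le k\le3g$, the projection of
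$$z^{-k}e=z^{-k}\nu+z^{-k}\varphi^-\tilde\delta$$
to $N_K$ along $P$ lies in $\Lambda$. So the $e\otimes e$ block of $E$ vanishes in every $\psi$-degree that can contribute in type $(g,1)$.

Let $v\in N^{ev}$ have degree at least $1$, and consider the graph sum for $C^P_{g,1}(v)$. Any contributing edge must end at a $\Lambda$-vertex with an insertion of degree greater than $1$. All other insertions at that vertex have degree at least $1$, so the vertex vanishes. Only one-vertex graphs remain. Writing $C^e$ for the theory in the frame $e$, we obtain
$$f^L_{g,1}(\bar v)+C^e_{g,1}(\ell(v))=C^P_{g,1}(v)\in\mathcal O .\tag{7}$$

### 5.5. Proof of part (3)

Put $\mathsf F=f^L_{g,0}$. By (1) and homogeneity, $f^L_{g,1}$ takes the value $(2g-2)\mathsf F$ on $z\cdot1$, and $\mathsf F'$ on $\mathsf h$.

The element $v_0=\mathbf a'z\cdot1+\mathbf a\,\mathsf h$ is orthogonal to $\tilde\delta$. Hence $\ell(v_0)=\langle\nu,v_0\rangle\in\mathcal O[[z]]$. The element $\nu_1$ has degree at least $2$, and $\ell(\nu_1)=1$. So $v=v_0-\ell(v_0)\nu_1$ is regular, has the same leading term as $v_0$, and satisfies $\ell(v)=0$. Applying (7) to $v$ gives
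$$a\mathsf F'+(2g-2)a'\mathsf F\in\mathcal O .$$
Equivalently, $(a^{2g-2}\mathsf F)'\in a^{2g-3}\mathcal O$. Integrating,
$$\mathsf F\in c_ga^{2-2g}+\mathcal O$$
for a constant $c_g$. This is the gap.

To find $c_g$, apply (7) to $v=z\cdot1$. By Proposition 2 and the relation $\kappa_j=\mathrm{ft}^*\kappa_j+\psi^j$,
$$\mathsf F+\ell_0^{2-2g}\int_{\overline{\mathcal M}_g}\exp\Big(\sum s_j\kappa_j\Big)\in\mathcal O .$$
By Lemma 9, the $z^j$-coefficient of $\ell(1)$ is $c(2j+1)!!\,\sigma^{-2j-2}(1+O(\sigma))$. Comparing leading poles gives
$$c_g=-\int_{\overline{\mathcal M}_g}\exp\Big(\sum s^0_j\kappa_j\Big),\qquad \exp\Big(-\sum s^0_jz^j\Big)=\sum_{j\ge0}(2j+1)!!\,z^j .$$
This integral is the genus $g$ free energy of the Bessel spectral curve [KN], which equals $-B_{2g}/(2g(2g-2))$ [IKT]. Hence $c_g=B_{2g}/(2g(2g-2))$. ∎

Since $c_g$ does not depend on $X$, its value and normalization also follow from the quintic. There $a^2=-5\Delta^2+O(\Delta^3)$ at $t=1$, and [CGYZ, Theorem 2] gives the leading pole $(-5)^{1-g}\frac{B_{2g}}{2g(2g-2)}\Delta^{2-2g}$.

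## 6. Proof of Corollary C

**Part (1).** The threefolds $Z_5$, $Z_{4,2}$, $Z_{3,3}$, $Z_{3,2,2}$, $Z_{2,2,2,2}$, $Z_{4,3}$, $Z_{6,2}$ are anticanonical in, respectively,
$$\mathbb P^4,\quad X_2,\quad X_3,\quad X_{2,2},\quad X_{2,2,2},\quad X_4\subset\mathbb P(1^5,2),\quad X_6\subset\mathbb P(1^5,3).$$
These fourfolds have index $\iota\ge2$. Quantum multiplication by the hyperplane class $H$ kills the primitive cohomology, by degree and monodromy invariance. On the ambient part, its characteristic polynomial is $x^{5-\iota}(x^\iota-rq)$ with $r\neq0$ [Pr]. The nonzero roots are simple and give the conifold point.

Each of the other six, $Z_6,Z_8,Z_{10},Z_{4,4},Z_{6,4},Z_{6,6}$, is a hyperplane section of a smooth Fano fourfold $X$ of index one, obtained by adding a variable of weight one. On the ambient part, the characteristic polynomial of $H\star$ is
$$(x+r_0q)^4\,(x+r_0q-rq)$$
for positive constants $r_0,r$ [Pr]. The last factor gives the conifold point. Let $e_0$ be its idempotent. We must show that this eigenvalue does not occur on the primitive cohomology $H_{\rm prim}$.

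The space $H_{\rm prim}$ is spanned by vanishing cycles that are conjugate up to sign [Lo2, Ch. 7]. So it is a nontrivial irreducible monodromy representation. It contains $H^{3,1}(X)$, which is nonzero by the Jacobian ring description.

If the eigenvalue occurred there, the corresponding factor of the algebra would be $\mathbb Ce_0\oplus H_{\rm prim}$. Its handle element is monodromy invariant, so it is a multiple of $e_0$. It is nonzero, because its pairing with $1$ is the dimension of the factor. The factor would then be semisimple. But classes in $H^{3,1}$ are nilpotent, since the quantum product adds the Hodge differences $p-q$. This contradiction shows that the eigenvalue is simple.

**Part (2).** For a toric Fano variety, small quantum cohomology is generated by divisors and is generically semisimple [OT]. On a semisimple branch with $U$-eigenvalue $u$, the eigenvalue of $H\star$ is $\partial_Hu$. Distinct branches therefore have generically distinct $u$, so $\Delta$ is squarefree.

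If $\Delta$ is squarefree, Theorem B applies at a general point of every component of $\{\Delta=0\}$. Fix a homogeneous algebraic complement $L$. Given the lower genera, the gap determines all polar parts of $f^L_{g,0}\in A$. Since $\mathbb C[q,t]$ is normal, the remaining ambiguity is a polynomial
$$\sum_{d\le2g-2}c_\beta\,q^\beta t^{2g-2-d}.$$
Its coefficients are related triangularly to the invariants $N_{g,\beta}$ with $d\le2g-2$. ∎
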